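\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Z}{{\mathbb Z}}
\nc{\CC}{{\mathbb C}}
\nc{\Af}{{\mathbb A}}
\nc{\Fq}{{\mathbb F}_q}
\nc{\Ql}{\overline{\mathbb Q}_\ell}
\nc{\A}{{\mathcal A}}
\nc{\K}{{\mathcal K}}
\nc{\PP}{{\mathcal P}}
\nc{\LL}{{\mathcal L}}
\nc{\M}{{\mathcal M}}
\nc{\N}{{\mathcal N}}
\nc{\F}{{\mathcal F}}
\nc{\Fam}{{\mathfrak F}}
\nc{\dd}{{\mathfrak d}}
\nc{\HH}{{\mathrm H}}
\nc{\one}{{\mathbf 1}}
\nc{\Fr}{\on{Fr}}
\nc{\Tor}{\on{Tor}}
\nc{\Sym}{\on{Sym}}
\nc{\ad}{\on{ad}}
\nc{\ol}{\overline}
\nc{\al}{\alpha}
\nc{\ga}{\gamma}
\nc{\eps}{\varepsilon}

\title[Whittaker patterns and quadratic twists]{Metaplectic Whittaker patterns and quadratic twists of $L$--functions over function fields}
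\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The mean values of the quadratic twists of an $L$--function are governed by a Dirichlet series in two variables. For $L$--functions of degree at most three this series arises from Whittaker coefficients of metaplectic Eisenstein series, and that explains its meromorphic continuation. From degree four on, the relevant root system is infinite, and neither the Eisenstein series nor its geometric counterpart is available. In this paper we show that enough of the geometric Whittaker theory survives to continue the series in every degree, over every function field whose constant field is large and of odd characteristic.

To be specific, let $X$ be a curve over $\Fq$ and $\sigma$ a pure local system of rank $r$ and weight $0$ on an open part of $X$. By \cite{Laf}, this covers all cuspidal representations of $GL_r$ with central character of finite order. We prove that
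$$Z(s,w)=\sum_\chi L(s,\sigma\otimes\chi)\,|D_\chi|^{-w},$$
where $\chi$ runs over the quadratic characters and $D_\chi$ is the conductor, is meromorphic for
$$\on{Re}s\geq \tfrac12,\qquad \on{Re}w>\tfrac12+\log_q C .$$
The constant $C$ depends on $r$ alone. It does not depend on the curve or on the ramification of $\sigma$, which may be wild. The line $\on{Re}w=\frac12$ is the conjectured limit of continuation \cite{DGH,DT}.

It follows that every moment of the quadratic twists of such an $L$--function has an asymptotic expansion in the powers $|D|^{1/2+1/(2a)}$, $a=1,2,\ldots$. The exponent of the error term tends to $\frac12$ as $q$ grows. When the monodromy of $\sigma$ is $SL_r$ we also evaluate the leading term of the first moment. This gives a mean value theorem on the critical line for $GL_r$, for all $r$.

The proof rests on a substitute for the geometric Casselman--Shalika formula of \cite{FGV}: the stalks of a certain perverse sheaf on the space of divisors are no larger than an exterior algebra. Precise statements, their limitations, and earlier work are discussed in Sect.~\ref{intr}.

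\section{Background and overview}\label{intr}

\ssec{Double Dirichlet series}

\sssec{}
Let $q$ be a power of an odd prime $p$, and $X$ a smooth projective geometrically connected curve of genus $g$ over $\Fq$. Let $S$ be a non-empty finite set of closed points and $U=X-S$. We identify $\Ql$ with $\CC$. Let $\sigma$ be a semi-simple lisse $\Ql$--sheaf on $U$ of rank $r\ge1$, all of whose Frobenius eigenvalues have absolute value $1$.

By a quadratic character we mean an id\`ele class character $\chi$ with $\chi^2=1$. We write $D_\chi$ for the sum of the points of $U$ at which it ramifies. Fix local characters $\eta_v$ with $\eta_v^2=1$ for $v\in S$, and let
$$\Fam_n=\{\chi:\ \chi_v=\eta_v \text{ for } v\in S,\ \deg D_\chi=n\}.$$
Let $L_U$ denote the $L$--function with the factors at $S$ removed, and put
$$Z=\sum_{n\geq1}q^{-nw}\sum_{\chi\in\Fam_n}L_U(s,\sigma\otimes\chi).$$
We regard $Z$ as a power series in
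$$y=q^{1/2-w},\qquad x=q^{1/2-s}.$$
Since $\sigma$ may be reducible, higher moments and mixed moments are included.

\sssec{}
For $r\leq3$ such series have a finite group of functional equations; see \cite{BFH1,BFH2,DGH}, and \cite{FF} for function fields. For $r\geq4$ the functional equations do not suffice. For constant $\sigma$ on the affine line, Diaconu and Twiss \cite{DT} conjectured continuation to $\on{Re}w>\frac12$, together with an expansion of the moments that refines \cite{CFKRS}. Secondary terms were obtained for the third moment in \cite{Di}, and for a weighted fourth moment in \cite{DPP}.

For all moments, still with $\sigma$ constant on the affine line and $q$ large, the main term with a small power saving is due to Bergstr\"om--Diaconu--Petersen--Westerland and Miller--Patzt--Petersen--Randal-Williams \cite{BDPW,MPPRW}. Their method is homological stability. Related homological bounds for character sums are given in \cite{Ma}.

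\sssec{}\label{denom}
Set
$$\rho=\frac1{4r+4},\qquad C=(4r+4)^{r+1}.$$
For $\al=(a;b_1,\ldots,b_r)\in\Z_{\geq0}^{r+1}$ write $|b|=\sum b_i$ and $|\al|=a+|b|$. In Sect.~\ref{mult} we define integers $m_\al\geq0$ that depend only on $r$. They are the weight multiplicities of a Lie algebra with $r+1$ generators.

Call a closed point $u\in U$ {\em admissible} if $\sigma(\Fr_u)$ is semi-simple. The admissible points contain a set of positive density. Indeed, the semi-simple elements of the reductive monodromy group of $\sigma$ contain a dense open subset. If $t_1,\ldots,t_r$ are the eigenvalues of $\sigma(\Fr_u)$, put $t^{2b}=\prod t_i^{2b_i}$ and
\begin{equation}\label{Delta}
\Delta_u=\prod_\al\Big(1-t^{2b}\,\big(q\,y^{2a}x^{2|b|}\big)^{\deg u}\Big)^{m_\al}.
\end{equation}

\begin{thmm}\label{one}
The series $Z$ continues meromorphically to the domain
$${\mathcal D}=\{(y,x):\ |y|\cdot\max(|x|,\rho)^r<1/C\},$$
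which contains the region $\on{Re}s\geq\frac12$, $\on{Re}w>\frac12+\log_qC$. For every admissible $u$, it becomes holomorphic on $\mathcal D$ after multiplication by finitely many of the factors of \eqref{Delta} with $a\geq1$.
\end{thmm}

\begin{thmm}\label{two}
Let $\on{Re}s=\frac12$. For every $\eps>0$, as $n\to\infty$,
$$\sum_{\chi\in\Fam_n}L_U(s,\sigma\otimes\chi)=\sum_{a\geq1,\ q^{1/2a}>C}Q_a(n)\,q^{(\frac12+\frac1{2a})n}+O\big((C+\eps)^nq^{n/2}\big).$$
Each $Q_a(n)$ is a finite linear combination of terms $n^j\zeta^n$ with $|\zeta|=1$. If $s=\frac12$ and the irreducible summands of $\sigma$ have determinants of finite order, then the $\zeta$ are roots of unity.
\end{thmm}

Implied constants may depend on everything except $n$.

\sssec{}
Suppose that $\det\sigma$ is trivial. For $\chi\in\Fam_n$ with $n\geq1$, the complete $L$--function satisfies
$$L(s,\sigma\otimes\chi)=\kappa\, x^{N}L(1-s,\sigma^\vee\otimes\chi),\qquad N=rn+N_0 .$$
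Here $\kappa$ and $N_0$ do not depend on $\chi$ or $n$. This follows from the product formula \cite{La2} and the fact that $\chi$ has root number $1$. Writing $q_v=q^{\deg v}$ and $L_v^\pm=\det(1\mp\sigma(\Fr_v)q_v^{-s})^{-1}$, define
$$M_\sigma(s)=\prod_{v\in S}L_v(s,\sigma\otimes\eta_v)\prod_{v\in U}\frac{2+q_v(L_v^++L_v^-)}{2(q_v+1)} .$$
This is $L_U(2s,\Sym^2\sigma)$ times a product that converges absolutely for $\on{Re}s>\frac14$.

\begin{thmm}\label{three}
Assume that $r\geq2$, that $\det\sigma$ is trivial, that the geometric monodromy group of $\sigma$ is $SL_r$, and that $q>C^4$. Let $\on{Re}s=\frac12$. As $n\to\infty$ with $\Fam_n\neq\emptyset$,
$$\frac1{|\Fam_n|}\sum_{\chi\in\Fam_n}L(s,\sigma\otimes\chi)=M_\sigma(s)+\kappa\,x^NM_{\sigma^\vee}(1-s)+O\big(q^{-(\frac14-\eps)n}\big).$$
\end{thmm}

\sssec{Remark.}
These results fall short of the conjectures in two ways. For fixed $q$ we do not reach $\on{Re}w=\frac12$, and for $q\leq C^2$ Theorem \ref{two} has no content. Also, we do not compute the $Q_a$ except in Theorem \ref{three}, and \eqref{Delta} is only an upper bound for the polar divisor.

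\ssec{Geometrization}

\sssec{}
Frenkel, Gaitsgory and Vilonen \cite{FGV} realized Whittaker functions by clean perverse sheaves on Drinfeld's compactification. They deduced that the cohomology underlying the Casselman--Shalika formula lives in a single degree. Gaitsgory \cite{Ga1,Ga2} twisted these sheaves metaplectically and pushed them forward to spaces of colored divisors. He obtained the factorizable sheaves attached to quantum groups, in the sense of \cite{BFS}.

The latter sheaves make sense for any Dynkin diagram. The diagram we need is the star with $r$ leaves. Sawin \cite{Sa} showed that the intersection cohomology sheaf $\PP$ on the space of divisors supplies the natural coefficients of multiple Dirichlet series at non-reduced divisors; see also \cite{DP,SW}. Its stalks compute the homology of a Nichols algebra $B$ \cite{KS}.

\sssec{}
The homology of $B$ is spread over a range of degrees that grows linearly, and this is the source of the poles of $Z$. We pass to a central extension $A_0$ of $B$, an analogue of the De Concini--Kac form of the quantum group. In finite type, such an extension is the tool by which Ginzburg and Kumar \cite{GK} computed the cohomology of the small quantum group. In our case $A_0$ reduces modulo $2$ to a polynomial ring, so its homology is bounded by an exterior algebra (Theorem \ref{four}).

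One should not use the extended algebra along the whole curve. Its center would then contribute the reciprocals of $L$--functions of tensor powers of $\sigma$, and their zeros would become spurious poles. Instead we construct a complex $\N$ that looks like $B$ away from a point $u$ and like $A_0$ at $u$. One filtration of $\N$ computes the trace of Frobenius and bounds the weights. A second filtration bounds the cohomological degrees and the Betti numbers. The global input to the second is Artin's vanishing theorem, which is indifferent to wild ramification.

The complex $\N$ is a tensor product over a convolution algebra of perverse sheaves. This construction is modelled on \cite{BG}.

\ssec{Contents}
Sect.~\ref{hopf} is algebraic. In Sect.~\ref{local} we translate it into statements about sheaves on spaces of polynomials, and in Sect.~\ref{global} we transport these sheaves to $X$. Sect.~\ref{estimate} contains the main estimate. In Sect.~\ref{proofs} we sieve out the non-reduced divisors and prove the three theorems.

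\ssec{Notation and conventions}
Degrees are pairs $d=(n,m)\in\Z_{\geq0}^2$, and $|d|=n+m$. We call $d$ {\em even} if both $n$ and $m$ are even.

Sheaves over a finite field are Weil sheaves, $\Fr$ is the geometric Frobenius, and cohomology is taken over the algebraic closure. Functors are derived. For weights we refer to \cite{De,BBD}. The word ``locally'' means ``after strict henselization''.

We use the $\infty$--categorical enhancement of the derived category only to form relative tensor products. In each degree $d$ these are given by finite bar complexes. Our convolutions are direct images under finite maps and so are $t$--exact. Hence algebra and module structures on perverse sheaves require no higher coherence data.

\section{Hopf algebras}\label{hopf}

\ssec{A central extension of the Nichols algebra}

\sssec{}\label{cat}
We work with $\Z^2$--graded vector spaces. The braiding of degree $(n,m)$ past degree $(n',m')$ is the flip multiplied by $(-1)^{nn'+mm'+mn'}$. In particular, even degrees braid trivially with all degrees. Hopf algebras are graded by $\Z_{\geq0}^2$, connected, and have finite-dimensional components. We use two standard facts.
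\begin{itemize}
\item The elements of lowest total degree in a Hopf ideal are primitive.
\item A Hopf algebra is free over each of its Hopf subalgebras. The proof of \cite[Theorem 4.4]{MM} applies without change.
\end{itemize}

Let $W$ be an $r$--dimensional space in degree $(0,1)$, let $x_0$ have degree $(1,0)$, and put $V=\CC x_0\oplus W$. The tensor algebra $T(V)$ is a Hopf algebra in which $V$ is primitive. Its primitive elements of total degree $2$ form the space
$$R=\CC x_0^2\oplus\Sym^2W .$$
The Nichols algebra $B$ is the quotient of $T(V)$ by the largest Hopf ideal that vanishes in total degree $1$. Let $A$ be the quotient by the largest Hopf ideal that vanishes in total degrees $\leq2$. Then $A$ maps onto $B$, and its space of primitive elements is $V\oplus R$.

\sssec{\bf Lemma.}\label{cubic}
{\em The map $T(V)/(R)\to B$ is bijective in total degree $3$.}

\begin{proof}
In degrees $(3,0)$ and $(0,3)$ both sides are components of exterior algebras.

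The algebra $B$ retracts onto $\Lambda(W)$. Hence multiplication identifies $B$ with $B^{co}\otimes\Lambda(W)$, where the algebra of coinvariants $B^{co}$ contains $x_0$ and is stable under $\ad(W)$. In degree $(1,2)$, the algebra $T(V)/(R)$ is spanned by the spaces $\ad(\Lambda^kW)(x_0)\cdot\Lambda^{2-k}W$ for $k=0,1,2$. For $\omega\in\Lambda^kW$, the coproduct of $\ad(\omega)(x_0)$ has component $2^k\omega\otimes x_0$ in $\Lambda^kW\otimes x_0$. So $\Lambda^kW$ embeds in $B^{co}$, and the spanning set stays independent in $B$.

Degree $(2,1)$ is treated by exchanging the roles of $x_0$ and $W$.
\end{proof}

The next statement is a variant of Lusztig's quantum Frobenius \cite[Chapter 35]{Lu} that is equivariant for $GL(W)$.

\sssec{\bf Proposition.}\label{center}
{\em There is a largest Hopf subalgebra $K\subset A$ that lives in even degrees. It is central, and $A/K_+A=B$.}

\begin{proof}
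The graded dual $A^*$ is generated by its components of degrees $(1,0)$, $(0,1)$, $(2,0)$, $(0,2)$. The first two generate $B^*$.

Let $\theta\in A^*$ have total degree $1$, and let $\phi\in A^*$ have degree $(2,0)$ or $(0,2)$. For $z\in R$ and $v\in V$, the reduced coproducts of $zv$ and $vz$ both equal $z\otimes v+v\otimes z$. So $\phi\theta-\theta\phi$ vanishes on $zv$ and $vz$. By Lemma \ref{cubic} it lies in $B^*$.

It follows that $[\phi,B^*_+]\subset B_+^*$, so $B^*_+A^*$ is a Hopf ideal. The quotient of $A^*$ by it is generated by the elements $\phi$. Its dual $K\subset A$ is therefore a Hopf subalgebra in even degrees. Any Hopf subalgebra in even degrees is annihilated by all $\theta A^*$, and hence lies in $K$.

By freeness of $A^*$ over $B^*$, the Hilbert series of $A$ is the product of those of $K$ and $B$. By freeness of $A$ over $K$, the surjection $A/K_+A\to B$ is then bijective.

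Finally, let $k\in K$ have least total degree such that $[v,k]\neq0$ for some $v\in V$. Then $[v,k]$ is primitive of total degree at least $3$, which is impossible.
\end{proof}

\ssec{Reduction modulo $2$}

\sssec{}\label{Azero}
Choose a basis $x_1,\ldots,x_r$ of $W$. It refines the grading to a grading by $\Z^{r+1}$. Each $\CC[x_i]$, $0\leq i\leq r$, is a Hopf quotient of $T(V)$, and its primitive elements are spanned by $x_i$ and $x_i^2$. Hence it is a quotient of $A$.

For a sequence ${\mathbf i}=(i_1,\ldots,i_k)$, the iterated coproduct gives an algebra homomorphism to a braided tensor product,
$$\varphi_{\mathbf i}:A\to\CC[x_{i_1}]\otimes\cdots\otimes\CC[x_{i_k}].$$
These are Feigin's homomorphisms; see \cite{Be}. Concatenation of sequences gives
\begin{equation}\label{concat}
(\varphi_{\mathbf i}\otimes\varphi_{\mathbf j})\circ\Delta=\varphi_{\mathbf{ij}}.
\end{equation}
So the intersection of all the kernels is a Hopf ideal. Let $A_0$ be the quotient of $A$ by it, and $K_0$ the image of $K$.

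A primitive element of $A_0$ is detected by the sequences of length one. So the primitive elements of $A_0$ are spanned by the $x_i$ and $x_i^2$. The algebra $A_0$ lies between $A$ and $B$, so $A_0/(K_0)_+A_0=B$. Comparing Hilbert series, we obtain
\begin{equation}\label{basech}
A\otimes_KK_0=A_0 .
\end{equation}

\begin{thmm}\label{four}
Coefficient by coefficient,
$$\sum_{i,d}\dim\Tor_i^{A_0}(\CC,\CC)_d\;\xi^i z^{|d|}\ \leq\ \prod_{k\geq1}(1+\xi z^k)^{(r+1)^k}.$$
\end{thmm}

\begin{proof}
Everything is defined over $\mathbb Q$. Let $A_\Z$ consist of the rational elements of $A_0$ whose images under all $\varphi_{\mathbf i}$ have integer coefficients. It is a subring. In each degree it is a lattice of full rank, and finitely many of the $\varphi_{\mathbf i}$ embed it as a direct summand in the product of their integral targets. Hence \eqref{concat} shows that the coproduct maps $A_\Z$ to $A_\Z\otimes A_\Z$.

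Modulo $2$ the braiding is trivial. So $A_\Z/2$ is a connected graded Hopf algebra over ${\mathbb F}_2$, and it embeds in a product of ordinary polynomial rings. It is therefore commutative and reduced. By Borel's theorem \cite[Theorem 7.11]{MM}, it is a tensor product of algebras with one generator. Being reduced, it is a polynomial ring.

This ring has at most $(r+1)^k$ generators of total degree $k$, and its $\Tor$ is the exterior algebra on them. In each degree the bar complex of $A_\Z$ is a finite complex of free abelian groups of finite rank. So its Betti numbers over $\CC$ are at most those over ${\mathbb F}_2$.
\end{proof}

\sssec{}\label{mult}
Since $K_0$ is commutative, its dual is the enveloping algebra of a Lie algebra $\mathfrak n$, and $K_0$ is a polynomial ring on ${\mathfrak n}^*$. The Lie algebra is generated by elements $f_0,\ldots,f_r$ dual to the $x_i^2$. Define
$$m_\al=\dim{\mathfrak n}_{2\al}.$$
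These numbers are symmetric in $b_1,\ldots,b_r$, and $\sum_{|\al|=k}m_\al\leq(r+1)^k$. In particular, \eqref{Delta} converges for $|y|,|x|\leq\rho$.

\sssec{\bf Lemma.}\label{levelone}
{\em If $a=1$, then $m_\al\leq1$, and $m_\al=0$ unless all $b_i\leq1$.}

\begin{proof}
In $A_0$ the elements $x_1,\ldots,x_r$ anticommute in pairs and have central squares. They generate a skew polynomial ring, which is a retract of $A_0$. The corresponding algebra of coinvariants is generated by the elements $\ad(x_{i_1}\cdots x_{i_k})(x_0)$ with distinct indices. So it lives in the cone $\{b_i\leq a\text{ for all }i\}$. The same holds for $B$ and its retract $\Lambda(W)$.

Dividing the two Hilbert series, we find that $\mathfrak n$ is spanned by $f_1,\ldots,f_r$ and by elements of this cone. In particular $f_1,\ldots,f_r$ commute, and the lemma follows.
\end{proof}

\section{The local model}\label{local}

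\ssec{Sheaves on spaces of polynomials}

\sssec{}\label{model}
Let the ground field be $\CC$, or a finite field of characteristic $p$, or its algebraic closure. Over a finite field, let $W$ carry an action of $\Fr$.

Let $\Af^d$ be the space of pairs $(D,f)$ of monic polynomials of degrees $(n,m)$. We call $(D,f)$ {\em generic} if $Df$ has no multiple root. We call it {\em good} if $D$ and $f$ are coprime and have no root of multiplicity $3$ or more. Let $j$ be the inclusion of the generic locus.

On that locus, let $\LL_d[-|d|]$ be the tensor product of two local systems: the quadratic Kummer sheaf of the function $\prod_{f(z)=0}D(z)$, and the local system with fiber $\bigotimes_{f(z)=0}W$. We define three perverse sheaves:
\begin{itemize}
\item $\PP_d=j_{!*}\LL_d$;
\item $\A_d$ is the intermediate extension of the restriction of $j_!\LL_d$ to the good locus;
\item $\K_d={}^p\HH^0(\delta^!\A_{2d})$, where $\delta(D,f)=(D^2,f^2)$.
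\end{itemize}
Thus $\delta_*\K$ is the largest subobject of $\A$ supported on squares.

We write $\K*\K$ for the convolution with respect to multiplication of polynomials, and $\one$ for its unit. We write $\K*\A$ for the convolution with respect to $((D_1,f_1),(D,f))\mapsto(D_1^2D,f_1^2f)$.

In degree $(2,0)$, the kernel of $j_!\LL\to\PP$ is the constant sheaf $\CC[1]$ on the diagonal. In degree $(0,2)$ it is $\Sym^2W[1]$. Taking products of these inclusions at the double roots gives a map $\K*\A\to\A$ over the good locus. Likewise we obtain a map $\K*\K\to\K$ over the generic locus.

\sssec{\bf Proposition.}\label{localprop}
{\em
\begin{enumerate}
\item These maps extend uniquely. They make $\K$ a commutative algebra and $\A$ a $\K$--module, and $\A\otimes_\K\one\simeq\PP$.
\item The stalk of $\PP_d$ at the origin has total dimension at most $(2r+2)^{|d|}$.
\item Suppose that the ground field is ${\mathbb F}_Q$ and that $\Fr(x_i)=\tau_ix_i$ for a basis of $W$. Then $\K$ has a quotient algebra $\K_0$ with the following properties.
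\begin{enumerate}
\item The stalk of $\A\otimes_\K\K_0$ at the origin has $\HH^{-i}\simeq\Tor_i^{A_0}(\CC,\CC)$.
\item The stalk cohomology of $\K_0$ at the origin is an exterior algebra on classes of cohomological degree $-1$. For each $\al$ there are $m_\al$ of them on $\Af^{(a,|b|)}$, with Frobenius eigenvalue $Q^{|\al|-1}\tau^{2b}$.
\end{enumerate}
\end{enumerate}}

\ssec{Proof of Proposition \ref{localprop}}

\sssec{}
We begin over $\CC$ and use the following theorem of Kapranov and Schechtman \cite[Sect.~3.3]{KS}. Its formulation for colored divisors can be found in \cite{Ga2} and \cite[Sect.~29]{GL}.

\medskip
\noindent{\bf Theorem.} {\em There is an equivalence $H\mapsto\Omega(H)$ between Hopf algebras as in Sect.~\ref{cat} and systems of perverse sheaves on the $\Af^d$ that are smooth along the diagonal strata and factorizable with respect to the braiding. It has the following properties.
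\begin{itemize}
\item $\Omega(H)$ is represented by a Cousin complex, functorial in $H$, whose stalks are sums of tensor products of components of $H$.
\item The stalk of $\Omega(H)$ at the origin is the bar complex of $H$.
\item $\Omega$ commutes with duality.
\item $\Omega(T(V))=j_!\LL$ and $\Omega(B)=\PP$.
\end{itemize}}
\medskip

The signs are such that the constant sheaf corresponds to the exterior algebra. The bar complex of $B$ has dimension at most $2^{|d|}(r+1)^{|d|}$ in degree $d$, which gives (2).

The largest subobject of $\Omega(H)_d$ supported on the main diagonal is given by the primitive elements of $H_d$. By factorization, the quotients $\Omega(A)$ and $\Omega(A_0)$ of $j_!\LL$ therefore have no subobjects supported off the good locus. Hence $\Omega(A)=\A$, and $\Omega(K)=\delta_*\K$ by Proposition \ref{center}.

Similarly, $\A_0:=\Omega(A_0)$ is the intermediate extension of its restriction to the good locus. There it is obtained from $j_!\LL$ by killing the elements $x_ix_k+x_kx_i\in\Sym^2W$, $i\neq k$, at the double roots of $f$. This description defines $\A_0$ over every ground field. We let $\K_0$ be the image of $\K$ in it.

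\sssec{}
If $K'$ lives in even degrees, then $\Omega(K'\otimes H)$ is the convolution of $\Omega(K')$ and $\Omega(H)$. Indeed, the convolution is factorizable, and its Hopf algebra $H'$ has $K'$ and $H$ as retracts. The product and coproduct give maps $K'\otimes H\to H'\to K'\otimes H$ whose composition is the identity. The Euler characteristics of the stalks at the origin show that the Hilbert series agree.

As $K$ is central, the multiplication $K\otimes A\to A$ is a map of Hopf algebras, and so is $K\otimes K\to K$. This gives the extensions in (1). They are unique because their targets have no subobjects on the complement.

As $A$ is free over $K$, the simplicial Hopf algebra $A\otimes K^{\otimes\bullet}$ resolves $B$. By \eqref{basech}, $A\otimes K^{\otimes\bullet}\otimes K_0$ resolves $A_0$. By the Eilenberg--Zilber theorem, their Cousin complexes resolve those of $B$ and $A_0$. Thus
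$$\A\otimes_\K\one\simeq\PP,\qquad \A\otimes_\K\K_0\simeq\A_0 .$$
Since $K_0$ is a polynomial ring, the stalk $\Tor^{K_0}(\CC,\CC)$ of $\K_0$ is the exterior algebra on ${\mathfrak n}^*$. So all the assertions that do not mention Frobenius hold over $\CC$.

\sssec{}
We pass to characteristic $p$ by the nearby cycles functor $\Psi$ over the valuation ring of $\ol{\mathbb Q}_p\simeq\CC$. Say that a complex on $\Af^d$ is {\em of Kummer type} if its pull-back to the space of ordered roots has the following property. On each stratum of the diagonal arrangement, its cohomology sheaves are extensions of quadratic Kummer sheaves of products of differences $z_i-z_k$.

The closure of such a stratum has a Fulton--MacPherson modification. It is an isomorphism over the stratum, and its boundary has normal crossings relative to $\Z$. This has two consequences. First, Kummer type is preserved by duality and by the functors attached to inclusions of strata. Second, $\Psi$ commutes with extension by zero of the above Kummer sheaves, by \cite[XIII, 2.1.11]{SGA7} and proper base change.

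Every complex on $\Af^d$ is a summand of the direct image of its pull-back. So, on complexes of Kummer type, $\Psi$ commutes with $*$--restriction and $!$--extension for unions of strata, and it preserves the dimensions of stalks. By duality it also commutes with $!$--restriction and $*$--extension. Moreover, $\Psi$ is $t$--exact and commutes with convolution. Hence it takes $\PP,\A,\K,\A_0,\K_0$ to their namesakes and preserves the statements proved above.

These sheaves have natural Weil structures. The maps in (1) respect them, by uniqueness.

\sssec{}
It remains to find the eigenvalues in (3b). The group $\HH^{-1}$ of the stalk of $\K_0$ is the fiber of its largest quotient supported on the main diagonal.

The sheaf $\K_0$ has no subobjects supported off the generic locus, so it embeds in $j_*j^*\K_0$. In weight $2\al$, the local system $j^*\K_0$ is a summand of the direct image of a constant sheaf on the ordered configuration space of $|\al|$ points, on which Frobenius acts by $\tau^{2b}$. The $*$--extension of a constant sheaf from the complement of a hyperplane arrangement has as constituents the constant sheaves on the flats, Tate twisted by minus the codimension. The main diagonal has codimension $|\al|-1$. This gives the eigenvalue $Q^{|\al|-1}\tau^{2b}$. \qed

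\section{Sheaves on spaces of divisors}\label{global}

\ssec{Definitions}

\sssec{}
Fix a uniformizer $\pi_v$ at every closed point $v$. A local character $\chi_v$ corresponds to the square class of $\epsilon\pi_v^e$, with $\epsilon$ a unit. Let $\langle\chi,v\rangle=\pm1$ be the quadratic residue symbol of $\epsilon$. Together with the parity of $e$ it determines $\chi_v$, and it equals $\chi(v)$ if $\chi_v$ is unramified.

A {\em datum} is a triple $\dd=(U,E,E')$, where $E=\sum e_vv$ and $E'=\sum e'_vv$ are effective divisors supported on $S=X-U$. We shall allow $U$ to shrink.

Let $\ol Y_d$ be the stack that classifies $(D,f,\M,\iota)$. Here $D$ and $f$ are effective divisors on $X$ of degrees $n$ and $m$, $\M$ is a line bundle, and $\iota$ is a section of $\M^{\otimes2}$ with divisor $D+E$. If it is not empty, it is a $\mu_2$--gerbe over a Galois cover of degree $4^g$ of $X^{(n)}\times X^{(m)}$. Let $Y_d$ be the part where $D$ and $f$ lie in $U$. Its coarse space is affine.

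An $\Fq$--point of $Y_d$ is a triple $(D,\chi,f)$, where $\chi$ is a quadratic character ramified exactly at the points of odd multiplicity in $D+E$. It has two automorphisms.

\sssec{}\label{sheaves}
The product of norms
$$\on{Nm}_f(\iota)\cdot\prod_{v\in S}\on{Nm}_v(\pi_v^{-e_v}\iota)^{e'_v}$$
is a section of the square of a line bundle on $\ol Y_d$. Its square roots define a local system of rank one on the generic locus of $Y_d$. Let $\LL_d[-|d|]$ be its tensor product with the local system whose fiber is $\bigotimes_{z\in f}\sigma^\vee_z$.

Define $\PP$ and $\A$ on $Y$ as in Sect.~\ref{model}. Define $\K$ on the spaces $U^{(n)}\times U^{(m)}$ in the same way, using the datum $(U,0,0)$ and the map $(D,f)\mapsto(2D,2f,{\mathcal O}(D))$. The monoid of pairs $(D_1,f_1)$ acts on $Y$ by
$$(D,f,\M)\mapsto(D+2D_1,\ f+2f_1,\ \M(D_1)).$$
This action multiplies the above section by the square of a canonical section. So the maps of Sect.~\ref{model} are again defined over the good and generic loci.

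Locally, $\ol Y_d$ is a product with one factor for each point of $X$ at which the divisors are concentrated. The above section is a unit times a product of functions on the factors. Hence $\LL$ is locally an external product, and at the points of $U$ its factors are local models.

The maps in Proposition \ref{localprop}(1) are unique, so their existence is a local question. We conclude that $\K$ is an algebra, that $\A$ is a $\K$--module, and that
\begin{equation}\label{AKP}
\A\otimes_\K\one\simeq\PP\quad\text{on } Y .
\end{equation}

\ssec{Restriction and traces}

\sssec{}
Let $T\subset U$ be finite, and let $\ga=(\ga_1,\ga_2)$ be a pair of effective divisors supported on $T$. Consider the locus in $Y$ where the part of $(D,f)$ on $T$ equals $\ga$. It is the stack $Y'$ attached to the datum
$$\dd_\ga=(U-T,\ E+\ga_1,\ E'+\ga_2).$$
Let $\PP_\ga$ be the tensor product, over the geometric points $z$ of $T$, of the stalks at the origin of the local models with $W=\sigma_z^\vee$, in the degrees given by $\ga$. Define $\A_\ga$ and $\K_\ga$ in the same way. Primes will denote the sheaves attached to $\dd_\ga$.

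\sssec{\bf Lemma.}\label{restr}
{\em The $*$--restrictions of $\PP$ and $\A$ to $Y'$ are $\PP_\ga\otimes\PP'$ and $\A_\ga\otimes\A'$. The analogous statement holds for $\K$. These isomorphisms respect the algebra and module structures.}

\begin{proof}
In an \'etale neighborhood of $Y'$, the divisors split into a part near $T$ and the rest. Divide the section of Sect.~\ref{sheaves} by the resultants of the parts near $T$, computed in the coordinates $\pi_v$. The quotient restricts on $Y'$ to the section attached to $\dd_\ga$.

This writes $\LL$ as a tensor product of two sheaves, the first of which is pulled back from the part near $T$. Locally the product is external, so it passes to the intermediate extensions. Compatibility with multiplication is an equality of maps of perverse sheaves on the neighborhood. It can be checked on the good locus, where it holds by definition. Now restrict to $Y'$.
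\end{proof}

\sssec{}\label{coeff}
For a closed point $v\in U$, consider the local model over the residue field of $v$ with $W=\sigma_v$. Let $c_v(d)$ be the trace of $\Fr_v$ on the stalk of $\PP_d[-|d|]$ at the origin.

For $n\leq1$ and fixed $D$, this sheaf is a symmetric power of a middle extension sheaf on the line. Therefore
\begin{equation}\label{smalln}
c_v(0,m)=\on{Tr}\Sym^m\sigma(\Fr_v),\qquad c_v(1,0)=1,\qquad c_v(1,m)=0\quad(m>0).
\end{equation}
For $|d|\geq2$, the support condition along the main diagonal places the stalk in degrees $\leq|d|-2$. Purity and Proposition \ref{localprop}(2) then give
\begin{equation}\label{cbound}
|c_v(d)|\leq(2r+2)^{|d|}\,q_v^{|d|/2-1}.
\end{equation}

Write $d_v=(n_v,m_v)$ for the multiplicities of $(D,f)$ at $v$, and set
$$Z_\dd=\sum_{(D,\chi,f)}\Big(\frac y{\sqrt q}\Big)^{\deg D}\Big(\frac x{\sqrt q}\Big)^{\deg f}\prod_{v\in S}\langle\chi,v\rangle^{e'_v}\prod_{v\in U}\langle\chi,v\rangle^{m_v}c_v(d_v).$$
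For a complex $\F$ on $Y_d$ put
$$\on{tr}(\F)=(-1)^{|d|}\sum_i(-1)^i\on{Tr}\big(q^{|d|/2}\Fr^{-1},\HH^i(Y_d,\F)\big).$$
The Verdier dual of $\PP_d$ is the same sheaf for $\sigma$ in place of $\sigma^\vee$, with Tate twist $|d|$. By Lemma \ref{restr} and the trace formula,
\begin{equation}\label{trace}
Z_\dd=2\sum_d\on{tr}(\PP_d)\,y^nx^m .
\end{equation}

\section{The main estimate}\label{estimate}

\ssec{A vanishing lemma}

\sssec{}
For a non-empty open $U'\subset U$, put
$$c(U')=2g+\sum_z(1+\nu_z).$$
Here $z$ runs over the geometric points of $X-U'$, and $\nu_z$ is the largest ramification slope of $\sigma$ at $z$. Thus $c(U-T)=c(U)+\deg T$.

In this subsection we work over $\ol{\mathbb F}_q$. Let $T\subset U$ be finite and non-empty, and let $Y'$ be attached to any datum with open set $U-T$. Let $Y''_d$ be the part of $\ol{Y'}_d$ where the divisors lie in $U$, and let $j_T:Y'_d\to Y''_d$ be the inclusion.

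\sssec{\bf Lemma.}\label{middle}
{\em The cohomology $\HH^i(Y''_d,j_{T!}\PP')$ vanishes for $i\neq0$. Its dimension $w_d$ for $i=0$ satisfies}
$$\sum_dw_d\,\rho^{|d|}\leq4^g\,2^{c(U-T)} .$$

\begin{proof}
Let $\F$ be $\PP'$ or $j_!\LL'$. The sheaf $j_{T!}\F$ is perverse, and $Y''_d$ has affine coarse space. By Artin's theorem the cohomology lives in degrees $\leq0$.

Locally on $\ol{Y'}_d$, the sheaf $\F$ is an external product in which the points near $S$ and the points near $T$ belong to different factors. So $*$--extension across $S$ commutes with $!$--extension across $T$. Our cohomology is therefore the compactly supported cohomology of a perverse sheaf on the part of $\ol{Y'}_d$ over $X-T$. That part has affine coarse space too, so the cohomology lives in degrees $\geq0$.

Apply Artin's theorem to the kernel of the surjection $j_!\LL'\to\PP'$. It shows that $w_d$ is at most the corresponding dimension for $j_!\LL'$. By \cite{La1}, that dimension is the compactly supported Euler characteristic $\chi_c(\LL'_d)$.

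Push $\LL'_d$ forward to the configuration space. Up to a shift, the result is $\bigotimes_{z\in f}\sigma^\vee_z$ tensored with a local system of rank at most $4^g$ whose monodromy is a finite $2$--group. As $p\neq2$, this second factor multiplies $\chi_c$ by its rank \cite{Il}.

Put ${\mathcal V}=\CC\oplus\sigma^\vee$. It remains to bound the compactly supported Betti numbers of the unordered configuration spaces of $U-T$ with coefficients in $\bigotimes_z{\mathcal V}_z$. On the ordered space, the extension by zero of the constant sheaf has the standard equivariant resolution by constant sheaves on the polydiagonals \cite{Ge}. A block of size $k$ carries a summand of the regular representation of the symmetric group on $k$ letters.

By the K\"unneth formula, the generating series of the total Betti numbers is therefore bounded by $\prod_k(1-z^k)^{-\beta_k}$, where
$$\beta_k=\dim\HH_c^\bullet(U-T,{\mathcal V}^{\otimes k})\leq(r+1)^k\,c(U-T).$$
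The last inequality follows from the Grothendieck--Ogg--Shafarevich formula. Finally, $(r+1)\rho=\frac14$ and $\rho\le\frac18$ give $\prod_k(1-\rho^k)^{-(r+1)^k}<2$.
\end{proof}

\ssec{Modification at one point}

\sssec{\bf Proposition.}\label{main}
{\em Let $\dd=(U,E,E')$ be a datum and $u\in U$ an admissible point. The power series $\Delta_uZ_\dd$ converges absolutely for $|y|,|x|\leq\rho$, and there}
$$|\Delta_uZ_\dd|\leq2\cdot4^g\,2^{c(U)}\,(2\Theta)^{\deg u},\qquad \Theta=\prod_{k\geq1}(1+q\rho^k)^{(r+1)^k}.$$

\sssec{\bf Step 1}
Let $i$ be the inclusion of the monoid of pairs of divisors supported on $u$. A sum of effective divisors is supported on $u$ only if both terms are. So $i^*$ is monoidal, and $\K\to i_*i^*\K$ is a map of algebras.

Through the coordinate $\pi_u$, the algebra $i^*\K$ is the tensor product of the stalks of the local models at the geometric points of $u$. Choose an eigenbasis of $\Fr_u$ in $\sigma^\vee_u$. Let $\mathcal E$ be the corresponding tensor product of the stalks of $\K_0$. We obtain a map of algebras $\K\to i_*{\mathcal E}$ that is compatible with Frobenius. Define
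$$\N=\A\otimes_\K i_*{\mathcal E}.$$

\sssec{\bf Step 2}
Filter $\mathcal E$ by the degree of the divisor. On the graded pieces $\K$ acts through its augmentation. By \eqref{AKP}, the complex $R\Gamma(Y,\N)$ acquires a Frobenius-equivariant filtration, finite in each degree, whose associated graded is
\begin{equation}\label{gr}
R\Gamma(Y,\PP)\otimes R\Gamma({\mathcal E}).
\end{equation}

Apply Proposition \ref{localprop}(3b) with $Q=q_u$ and $\tau_i=t_i^{-1}$. The classes of type $\al$ at the geometric points of $u$ are permuted cyclically by Frobenius. They contribute to the trace exactly the factor of \eqref{Delta} indexed by $\al$. Hence, by \eqref{trace},
\begin{equation}\label{traceN}
\Delta_uZ_\dd=2\sum_d\on{tr}(\N_d)\,y^nx^m .
\end{equation}

We now bound the eigenvalues of the normalized operator $q^{|d|/2}\Fr^{-1}$. On the part of $\mathcal E$ in cohomological degree $-i''$ they have absolute value $q^{i''}$. The group $\HH^{-i'}(Y_d,\PP)$ vanishes for $i'<0$ and has weights $\geq|d|-i'$. So there they have absolute value at most $q^{i'/2}$. By \eqref{gr}, the eigenvalues on $\HH^{-i}(Y_d,\N)$ have absolute value at most $q^i$. Thus
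\begin{equation}\label{weights}
|\on{tr}(\N_d)|\leq\sum_{i\geq0}q^i\dim\HH^{-i}(Y_d,\N).
\end{equation}

\sssec{\bf Step 3}
Over $\ol{\mathbb F}_q$, stratify $Y_d$ by the part $\ga$ of $(D,f)$ that is supported on $u$. Restriction to the disjoint union of these strata commutes with convolution. So, by Lemma \ref{restr}, the tensor product defining $\N$ splits into a factor at $u$ and a factor away from $u$.

The factor away from $u$ is $\A'\otimes_{\K'}\one=\PP'$. The factor at $u$ is the tensor product $(\A_0)_\ga$ of the stalks of $\A\otimes_\K\K_0$ at the geometric points of $u$. Hence $R\Gamma(Y_d,\N)$ has a filtration with graded pieces
$$(\A_0)_\ga\otimes R\Gamma(Y''_{d-\deg\ga},\,j_{u!}\PP').$$

By Lemma \ref{middle}, the second factor lives in degree $0$. The first is bounded by Proposition \ref{localprop}(3a) and Theorem \ref{four}, which we apply with $\xi=q$ and $z=\rho$ at each geometric point of $u$. We obtain
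$$\sum_{d,i}q^i\rho^{|d|}\dim\HH^{-i}(Y_d,\N)\leq\Theta^{\deg u}\cdot4^g\,2^{c(U)+\deg u}.$$
Together with \eqref{traceN} and \eqref{weights}, this proves Proposition \ref{main}. \qed

\section{Proofs of Theorems \ref{one}, \ref{two} and \ref{three}}\label{proofs}

\ssec{Changing the point}

\sssec{}\label{cheb}
The zero divisor of $\Delta_u$ is a union of curves $y^{a_0}x^{b_0}=\xi$, with $a_0$ and $b_0$ coprime. Fix such a curve, and let $o(u)$ be the order of $\Delta_u$ along it.

Since $|t_i|=1$, a factor of \eqref{Delta} can vanish on the curve only if $(2a,2|b|)=k\cdot(a_0,b_0)$, where $k$ is determined by $q|\xi|^k=1$. Put $\lambda=q\xi^k$. If $\lambda$ is not an $\ell$--adic unit, then $o(u)=0$ for all $u$.

Otherwise, let $\Gamma\subset GL_r\times{\mathbb G}_m$ be the arithmetic monodromy group of $\sigma\oplus\lambda^{\deg}$. For $(h,z)\in\Gamma$, where $h$ has eigenvalues $t_i$, consider the polynomial
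\begin{equation}\label{poly}
\prod_{(2a,2|b|)=k(a_0,b_0)}(\mathsf T-z\,t^{2b})^{m_\al}.
\end{equation}
By the symmetry of $m_\al$, its coefficients are regular functions on $\Gamma$. The multiplicity of its root $\mathsf T=1$ is therefore upper semi-continuous, and at $\Fr_u$ this multiplicity equals $o(u)$. The semi-simple elements contain a dense open subset of $\Gamma$. So Chebotarev's theorem gives the following.

\sssec{\bf Lemma.}\label{minimum}
{\em The minimum of $o(u)$ over the admissible points is attained infinitely often. If it is positive, then \eqref{poly} vanishes at $\mathsf T=1$ on all of $\Gamma$.}

\sssec{\bf Corollary.}\label{uniform}
{\em Fix an admissible $u\in U$ and $\rho'<\rho$. Let $h$ be any reduced divisor on $U$, possibly containing $u$, and $\dd$ any datum with open set $U-h$. Then $\Delta_uZ_\dd$ is holomorphic for $|y|,|x|<\rho$. It is $O(3^{\deg h})$ for $|y|,|x|\leq\rho'$, uniformly in $h$ and $\dd$.}

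\begin{proof}
By Proposition \ref{main}, $\Delta_{u'}Z_\dd$ is holomorphic for every admissible $u'\notin h$. Lemma \ref{minimum} then gives the first assertion.

Increasing $\rho'$, we may assume that $q\rho'^{\,2k}\neq1$ for all $k$. On the torus $|y|=|x|=\rho'$ we have, for every $u'$,
$$|\Delta_{u'}|\geq\prod_\al\big|1-q\rho'^{\,2|\al|}\big|^{m_\al}>0 .$$
The admissible points contain a set of positive density, so we can choose $u'\notin h$ with $\deg u'=O(\log(2+\deg h))$. Proposition \ref{main} now bounds $\Delta_uZ_\dd$ on the torus by $2^{\deg h}$ times a polynomial in $\deg h$. We conclude by the maximum principle.
\end{proof}

\ssec{Proof of Theorem \ref{one}}

\sssec{}
Let $E$ be the sum of the points of $S$ at which $\eta_v$ ramifies, and let $\dd=(U,E,E')$. Denote by $Z^\flat_\dd$ the part of $Z_\dd$ in which $D$ is reduced. By \eqref{smalln},
$$Z_\dd^\flat=\sum_\chi q^{-w\deg D_\chi}L_U(s,\sigma\otimes\chi)\prod_{v\in S}\langle\chi,v\rangle^{e'_v}.$$
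By orthogonality, $Z$ together with its omitted term $n=0$ is a linear combination of these series, with $e'_v\in\{0,1\}$.

We sieve as in \cite{Di,DT}. The indicator of reduced $D$ is $\sum_{2h\leq D}\mu(h)$. Separating the part $\ga=(d_v)_{v\in h}$ of $(D,f)$, we get an identity of formal power series:
$$Z^\flat_\dd=\sum_h\mu(h)\sum_{\ga:\ n_v\geq2}Z_{\dd_\ga}\prod_{v\in h}c_v(d_v)\,q_v^{-|d_v|/2}\,(y^{n_v}x^{m_v})^{\deg v}.$$
Multiply it by $\Delta_u$, and let $|y|,|x|\leq\rho'$. By \eqref{cbound} and Corollary \ref{uniform}, the right side is dominated by a constant times
$$\prod_{v\in U}\Big(1+3^{\deg v}q_v^{-1}\sum_{n\geq2,\,m\geq0}\big((2r+2)\rho^{\deg v}\big)^{n+m}\Big).$$
The factor at $v$ is $1+O\big(q_v^{-1}(3\rho^2)^{\deg v}\big)$, so the product converges. Hence $\Delta_uZ_\dd^\flat$ is holomorphic for $|y|,|x|<\rho$.

Setting $y=0$, we see that the term $n=0$ becomes holomorphic after multiplication by the factors of $\Delta_u$ with $a=0$. Therefore $\Delta_uZ$ is holomorphic in the same bidisc.

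\sssec{}\label{cauchy}
Only finitely many factors of $\Delta_u$ vanish in the bidisc. Let $\Pi$ be the product of the equations $y^{a_0}x^{b_0}-\xi$ of the polar curves of $Z$ in the bidisc, each raised to the order of the pole. For every admissible $u$, it divides a finite product of factors of $\Delta_u$.

For $\chi\in\Fam_n$ with $n\geq1$, the function $L_U(s,\sigma\otimes\chi)$ is a polynomial in $x$ of degree $rn+O(1)$. In particular $Z$ has no polar curve with $a_0=0$. Write
$$\Pi Z=\sum_n G_n(x)\,y^n .$$
Then $G_n$ is a polynomial of degree at most $rn+O(1)$, and $G_n=O(\rho'^{-n})$ on $|x|=\rho'$. Hence, for $|x|\geq\rho'$,
$$G_n(x)=O\big(\rho'^{-n}\,(|x|/\rho')^{rn+O(1)}\big).$$
Letting $\rho'$ tend to $\rho$, we see that $\Pi Z$ is holomorphic on $\mathcal D$. \qed

\ssec{Proof of Theorem \ref{two}}
Fix $x$ with $|x|=1$. By Theorem \ref{one}, $Z$ is meromorphic for $|y|<1/C$. It has finitely many poles there, all on the circles $|y|=q^{-1/2a}$. The sum in Theorem \ref{two} is $q^{n/2}$ times the coefficient of $y^n$. So the expansion follows from the residue theorem.

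Now assume that the summands of $\sigma$ have determinants of finite order. Then the geometric monodromy group of $\sigma$ has finite index in the arithmetic one \cite[1.3.12]{De}. Consider a polar curve, and let $\lambda$ be as in Sect.~\ref{cheb}. If $\lambda$ had infinite order, $\Gamma$ would contain $\{1\}\times{\mathbb G}_m$. This contradicts Lemma \ref{minimum}. So $\lambda$ is a root of unity. At $x=1$ the corresponding poles satisfy $qy^{2a}=\lambda$, which proves the last assertion. \qed

\ssec{Proof of Theorem \ref{three}}

\sssec{}\label{equi}
We recall how the family is distributed. Let $T\supset S$ be finite, and prescribe the components of $\chi$ on $T$. By class field theory, the possible conductors outside $T$ are the reduced divisors in one coset of the squares in a ray class group, and each occurs the same number of times.

Detect this coset by characters and apply Weil's theorem. The number of $\chi$ whose conductor outside $T$ has degree $n'$ is then $c_Tq^{n'}+O(q^{n'/2})$, if $n'$ has the appropriate parity. The constant $c_T>0$ does not depend on the prescribed components.

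Thus $|\Fam_n|=c_Sq^n+O(q^{n/2})$ for one parity of $n$, and $\Fam_n$ is empty for the other. The components at the points $v\in U$ become independent as $n\to\infty$, and $v$ is split or inert with probability $q_v/(2q_v+2)$ each. By dominated convergence, the average in Theorem \ref{three} tends to $M_\sigma(s)$ when $|x|$ is small.

\sssec{}
Consider a polar curve with $a=1$. By Lemma \ref{levelone}, only $b\in\{0,1\}^r$ occur in \eqref{poly}. Apply Lemma \ref{minimum} to a generic element of $SL_r\times\{1\}\subset\Gamma$. It shows that $|b|$ is $0$ or $r$. Then $t^{2b}=1$ on all of $\Gamma$, and the same lemma gives $\lambda=1$. So the only possible poles with $a=1$ are simple poles along
$$y=\pm q^{-1/2},\qquad yx^r=\pm q^{-1/2}.$$

Let $x$ lie in a thin annulus around the unit circle, with $x^{2r}\neq1$. Since $q>C^4$, the residue theorem shows that the average equals
$$R_1(x)+x^{rn}R_2(x)+O\big(q^{-(\frac14-\eps)n}\big),$$
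locally uniformly in $x$, with $R_1$ and $R_2$ meromorphic.

The function $R_1$ comes from the residues along $y=\pm q^{-1/2}$. It therefore continues meromorphically to the unit disc. For small $|x|$ it is the limit of the averages, so $R_1=M_\sigma$ by Sect.~\ref{equi}.

For $|x|>1$, divide the average by $\kappa x^N$. By the functional equation, the result is the average for $\sigma^\vee$ at $1/x$. By what we have just proved, it tends to $M_{\sigma^\vee}(1-s)$. Hence $x^{rn}R_2=\kappa x^NM_{\sigma^\vee}(1-s)$.

Finally, $\Sym^2\sigma$ has no geometric invariants, so both main terms are holomorphic on the annulus. The maximum principle extends the estimate to the points with $x^{2r}=1$. \qed

\begin{thebibliography}{MPPRW}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\em Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[Be]{Be} A.~Berenstein, {\em Group-like elements in quantum groups, and Feigin's conjecture}, arXiv:q-alg/9605016.

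\bibitem[BDPW]{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen, C.~Westerland, {\em Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

\bibitem[BFS]{BFS} R.~Bezrukavnikov, M.~Finkelberg, V.~Schechtman, {\em Factorizable sheaves and quantum groups}, Lecture Notes in Math. {\bf 1691}, Springer, 1998.

\bibitem[BG]{BG} A.~Braverman, D.~Gaitsgory, {\em Deformations of local systems and Eisenstein series}, Geom. Funct. Anal. {\bf 17} (2008).

\bibitem[BFH1]{BFH1} D.~Bump, S.~Friedberg, J.~Hoffstein, {\em On some applications of automorphic forms to number theory}, Bull. Amer. Math. Soc. {\bf 33} (1996).

\bibitem[BFH2]{BFH2} D.~Bump, S.~Friedberg, J.~Hoffstein, {\em Sums of twisted $GL(3)$ automorphic $L$-functions}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[CFKRS]{CFKRS} J.~B.~Conrey, D.~Farmer, J.~Keating, M.~Rubinstein, N.~Snaith, {\em Integral moments of $L$-functions}, Proc. London Math. Soc. {\bf 91} (2005).

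\bibitem[De]{De} P.~Deligne, {\em La conjecture de Weil II}, Publ. Math. IH\'ES {\bf 52} (1980).

\bibitem[Di]{Di} A.~Diaconu, {\em On the third moment of $L(\frac12,\chi_d)$ I: the rational function field case}, J. Number Theory {\bf 198} (2019).

\bibitem[DGH]{DGH} A.~Diaconu, D.~Goldfeld, J.~Hoffstein, {\em Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. {\bf 139} (2003).

\bibitem[DP]{DP} A.~Diaconu, V.~Pa\c{s}ol, {\em Moduli of hyperelliptic curves and multiple Dirichlet series}, arXiv:1808.09667.

\bibitem[DPP]{DPP} A.~Diaconu, V.~Pa\c{s}ol, A.~Popa, {\em Quadratic Weyl group multiple Dirichlet series of type $D_4^{(1)}$}, arXiv:2111.11062.

\bibitem[DT]{DT} A.~Diaconu, H.~Twiss, {\em Secondary terms in the asymptotics of moments of $L$-functions}, arXiv:2008.13297.

\bibitem[FF]{FF} B.~Fisher, S.~Friedberg, {\em Sums of twisted $GL(2)$ $L$-functions over function fields}, Duke Math. J. {\bf 117} (2003).

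\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, {\em Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. {\bf 153} (2001).

\bibitem[Ga1]{Ga1} D.~Gaitsgory, {\em Twisted Whittaker model and factorizable sheaves}, Selecta Math. {\bf 13} (2008).

\bibitem[Ga2]{Ga2} D.~Gaitsgory, {\em On factorization algebras arising in the quantum geometric Langlands theory}, Adv. Math. {\bf 391} (2021).

\bibitem[GL]{GL} D.~Gaitsgory, S.~Lysenko, {\em Metaplectic Whittaker category and quantum groups: the ``small'' FLE}, arXiv:1903.02279.

\bibitem[Ge]{Ge} E.~Getzler, {\em Resolving mixed Hodge modules on configuration spaces}, Duke Math. J. {\bf 96} (1999).

\bibitem[GK]{GK} V.~Ginzburg, S.~Kumar, {\em Cohomology of quantum groups at roots of unity}, Duke Math. J. {\bf 69} (1993).

\bibitem[Il]{Il} L.~Illusie, {\em Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}, Ast\'erisque {\bf 82--83} (1981).

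\bibitem[KS]{KS} M.~Kapranov, V.~Schechtman, {\em Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. {\bf 16} (2020); arXiv:1904.09325.

\bibitem[Laf]{Laf} L.~Lafforgue, {\em Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. {\bf 147} (2002).

\bibitem[La1]{La1} G.~Laumon, {\em Comparaison de caract\'eristiques d'Euler--Poincar\'e en cohomologie $\ell$-adique}, C. R. Acad. Sci. Paris {\bf 292} (1981).

\bibitem[La2]{La2} G.~Laumon, {\em Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES {\bf 65} (1987).

\bibitem[Lu]{Lu} G.~Lusztig, {\em Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[Ma]{Ma} Z.~Y.~Ma, {\em Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over ${\mathbb F}_q[t]$}, arXiv:2606.26440.

\bibitem[MPPRW]{MPPRW} J.~Miller, P.~Patzt, D.~Petersen, O.~Randal-Williams, {\em Uniform twisted homological stability}, arXiv:2402.00354.

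\bibitem[MM]{MM} J.~Milnor, J.~Moore, {\em On the structure of Hopf algebras}, Ann. of Math. {\bf 81} (1965).

\bibitem[Sa]{Sa} W.~Sawin, {\em General multiple Dirichlet series from perverse sheaves}, J. Number Theory {\bf 262} (2024).

\bibitem[SW]{SW} W.~Sawin, I.~Whitehead, {\em Functional equations of axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra}, arXiv:2507.08662.

\bibitem[SGA7]{SGA7} P.~Deligne, N.~Katz, {\em Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. {\bf 340}, Springer, 1973.

\end{thebibliography}

\end{document}
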